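# From flat water to a touching wave, without a computer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cadiot and Haziot proved, with computer assistance, that the branch of periodic gravity waves with $g=1$, vorticity $\gamma=-5$ and depth $h=2$ starts from flat water, overturns, and then touches itself above the trough. We prove this by hand for all $\gamma<0$, $0<g\le\gamma^2/25$ and $h\ge2$. The proof is one a priori estimate, obtained by testing the equation against four functions. We do not recover their parametrization by the mass flux or their numerical enclosures, so we do not reprove their theorem at full strength.

## 1. Introduction

For a $2\pi$-periodic function $f$, let $\langle f\rangle$ be its mean and put $[f]_k=\langle f\cos kx\rangle$. Let $K$ be the Fourier multiplier with symbol $K_k=k\coth kh$ and $K_0=0$. A symmetric wave of constant vorticity $\gamma$ and conformal depth $h$ consists of constants $m,Q$ and an even function $\eta$ with $\langle\eta\rangle=h$, such that [5]

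$$\Big(\frac mh+\frac{\gamma\langle\eta^2\rangle}{2h}+\frac\gamma2K(\eta^2)-\gamma\eta(1+K\eta)\Big)^2=(Q-2g\eta)\big((1+K\eta)^2+\eta'^2\big).\tag{1}$$

The surface is $(\xi,\eta)$, where $\xi$ is odd and $\xi'=1+K\eta$. It *overhangs* if $\min\xi'<0$.

Call a solution *regular* if $\eta$, $Q-2g\eta$ and $\xi'^2+\eta'^2$ are positive, and $\eta'<0$ and $0<\xi<\pi$ on $(0,\pi)$. The surface is then injective, and $\xi+i\eta$ extends to a conformal map of the strip of depth $h$ whose derivative has no zero in the closed strip [5].

Throughout, $\gamma<0$ and $G=g/\gamma^2$. Let $c>0$ solve $c^2\coth h=c+G$, and put $\bar m=\gamma h^2/2+|\gamma|hc$. Our input is the following published theorem.

**Theorem A** (Constantin, Strauss and Vărvărucă [3]; restated in [4, Theorem 2]). *There is a continuous curve $s\mapsto(m,Q,\eta_s)\in\mathbb R^2\times C^{2,1/2}$, $s\ge0$, of solutions of (1), with local real-analytic reparametrizations. It starts at the flat state with $m=\bar m$, and $\eta_s=h+s\cos x+o(s)$. For some $s_*\in(0,\infty]$ the solutions with $0<s<s_*$ are regular, and one of the following holds.*

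* *(A1) $s_*=\infty$, and either the curve is unbounded or $\inf_{s,x}(Q-2g\eta_s)=0$.*
* *(A2) $s_*<\infty$, and at $s=s_*$ one has $\xi(x_0)=\pi$ for some $x_0\in(0,\pi)$.*

Theorem A does not say which alternative occurs, or whether any wave overhangs. The previous results on this question are as follows.

* Hur and Wheeler found exact solutions for $g=0$, $h=\infty$ [7]. They perturbed these into overhanging and touching waves for sufficiently small gravity [8].
* Gonçalves [6] obtained a curve from a laminar flow to a touching wave for sufficiently small gravity and sufficiently large depth. The thresholds are not explicit.
* Cadiot and Haziot [2] treated $(g,\gamma,h)=(1,-5,2)$ by Newton–Kantorovich arguments in interval arithmetic, using 200 Fourier modes on ten parameter intervals.

**Theorem 1.** *Let $\gamma<0$, $0<g\le\gamma^2/25$ and $h\ge2$. Then:*

1. *Alternative (A2) holds, so the regular waves end in a wave that touches itself above the trough.*
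2. *For $0\le s\le s_*$ the profile is smooth and $Q-2g\eta_s\ge0.6\gamma^2$.*
3. *The surface is a graph for small $s$. There is $s_1\in(0,s_*)$ with $\min\xi'=0$ at $s_1$ and $\min\xi'<0$ for all $s\in(s_1,s_*]$. In particular, the waves with $s_1<s<s_*$ are regular and overhanging.*

**What is new.** Theorem 1 gives the qualitative conclusion of [2] at the parameters of [2], with no computer and no lemma from that paper. It also decides the alternative in Theorem A on an explicit unbounded parameter region.

**What is not proved.** Cadiot and Haziot also parametrize their branch by $m\in[-1,\bar m]$, including a nonphysical part beyond the touching wave. They place the two transitions in $[-0.698,-0.6707]$ and $[-0.8884,-0.8781]$, show that each occurs once, and isolate an overhanging wave at $m=-0.85$. We do not reprove these statements. (For their parameters the dispersion relation gives $\bar m=0.0249\ldots$. The value $-0.061$ in [2] appears to be a misprint.)

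**Method.** After a Möbius change of variable, each Hur–Wheeler solution is a single Fourier mode. We write a wave as such a mode plus an orthogonal remainder $z$. Testing the equation against $z$ controls $z$, and three more test functions control the parameters. This traps the curve until the surface touches itself.

All decimals in inequalities are rounded in the safe direction.

## 2. A cubic equation

Put $y=\eta+(m/|\gamma|-\langle\eta^2\rangle/2)/h$. Write $y=\alpha+t$, where the constant $\alpha$ is chosen later, and define $b$ by $(Q-2g\eta)/\gamma^2=b-2Gt$. The next lemma is a form of the Babenko-type equation of [3].

**Lemma 2.** *A regular solution satisfies*

$$y^2+2Gt-b+\sigma+\Big(\tfrac13K(t^3)-tK(t^2)+t^2Kt\Big)-2bKt+G\big(2tKt+K(t^2)\big)=0,\tag{2}$$

*where*

$$\sigma=2\sum_{k\ge1}\sigma_kX_k,\qquad \sigma_k=\frac{k^2}{\sinh^2kh},\qquad X_k=\tfrac14[t^2]_k^2+[t]_k\big[bt-Gt^2-\tfrac13t^3\big]_k .$$

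*Proof.* Let $\mathcal A$ be the algebra of surface values of periodic holomorphic functions in the strip that are real on the bottom. Its real elements are constants, and it contains $\Lambda f=Kf+if'$ for real $f$.

Put $Z=1+\Lambda y$ and $\Phi=-\frac12\Lambda(y^2)$. Then $J=yZ+\Phi$ is real, and (1) says $J^2=(b-2Gt)|Z|^2$. Equivalently,

$$\Phi^2+Z\Xi=0,\qquad \Xi=y^2Z+2y\Phi-(b-2Gt)\bar Z.$$

Since $1/Z\in\mathcal A$, we have $\Xi\in\mathcal A$. The function $\Xi-\Lambda(bt-Gt^2-y^3/3)$ is real, so it equals a constant $-\sigma$. This is (2), because the cubic bracket in (2) is unchanged by adding a constant to $t$.

To find $\sigma$, take the mean of $\Phi^2+Z\Xi=0$ and use $\langle\Lambda f_1\,\Lambda f_2\rangle=2\sum\sigma_k[f_1]_k[f_2]_k$. The expression $\frac14[t^2]_k^2-\frac13[t]_k[t^3]_k$ is also unchanged by adding a constant to $t$. ∎

Write $K_k=k+r_k$ and $r=r_1$, so that $\sigma_k=r_k(2k+r_k)$. The quantities $r$ and $r_k/r$ decrease with $h$. Hence for $h\ge2$,

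$$r\le0.0374,\quad r_2\le0.036r,\quad r_k\le ke^{-4(k-1)}r,\quad \sum_{k\ge2}r_k\le0.037r,\quad \sum_{k\ge2}\sigma_k\le0.151r.$$

## 3. The trapping region

For $0<A<1$ set

$$q=A^2,\quad C=\frac{1+q}{1-q},\quad S=\frac{2A}{1-q},\quad E=C+1=\frac2{1-q}.$$

Then $S=AE$ and $C-1=AS$. With $\zeta=e^{ix}$, define the angle $\varphi$ by $e^{i\varphi}=\beta=(\zeta-A)/(1-A\zeta)$. Its derivative is the Poisson kernel

$$P=\frac{d\varphi}{dx}=\frac1{C-S\cos x}=C+S\cos\varphi .$$

We have $\langle\cos n\varphi\rangle=(-A)^n$, and

$$[P]_k=A^k,\qquad[P^2]_k=A^k(k+C),\qquad[P^3]_k=\tfrac12A^k(k^2+3kC+3C^2-1).\tag{3}$$

A *frame* for $\eta$ is a pair $(A,\lambda)$ such that $\eta=\text{const}+2\lambda P+z$, with $z$ orthogonal to $1,P,P^2$ in $L^2(dx)$. Given a frame, choose $\alpha$ so that

$$t=t^0+z,\qquad t^0=2\lambda(P-C)=2d\cos\varphi,\qquad z=2\sum_{n\ge2}z_n\cos n\varphi,$$

where $d=\lambda S$. Put

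$$a=\lambda A=d/E,\qquad \omega=b-d^2,\qquad \nu=\omega-\lambda(1+2GE),\qquad N^2=\sum(n-2)z_n^2 .$$

The Hur–Wheeler solutions have $\lambda=1$, $\nu=0$ and $z=0$. The trapping region is

$$d\le1.4,\quad 0.72\le\lambda\le1.1,\quad -0.07\le\nu\le0.25,\quad N\le0.19\lambda q,\quad \sum|z_n|\le d/6.\tag{T}$$

**Proposition 3.** *Let $0\le G\le0.04$ and $h\ge2$. Suppose that a regular solution has a frame satisfying (T). Then every inequality in (T) is strict. Moreover $b-2Gt\ge0.6$, and $m$, $Q$ and every $C^j$ norm of $\eta$ are bounded independently of the solution.*

We assume (T) until the end of Section 6. With $B=b+4G\lambda C$, it gives

$$\begin{gathered}q\le0.374,\quad A\le0.613,\quad C\le2.2,\quad a\le0.535,\quad d\le3.2a,\quad \lambda C\le1.79,\\ \lambda q\le0.1925d,\quad N\le0.0366d\le0.0513,\quad |z|\le d/3,\\ \max(0.65,\,0.9\lambda)\le\omega\le1.59,\quad b\le3.55,\quad B\le3.84 .\end{gathered}$$

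Here we used $\lambda C=\sqrt{\lambda^2+d^2}$ and $\lambda q/d=A/E\le3^{-3/2}$. These bounds are used below without comment.

Put $\rho^2=\frac12\langle z^2\rangle$, $\Pi=\sum z_n^2$ and $\mathcal E=\sum nz_n^2$. For $f=2\sum_{n\ge1}f_n\cos n\varphi$, define

$$T_n(f)=2\sum_{j+k=p+n}\min(j,k,p,n)f_jf_kf_p,$$

where $j,k,p\ge1$.

**Lemma 4.**

* (a) $\rho\le N$, $\ |[z]_k|\le\rho$, $\ |[z]_1|\le q\rho$, $\ |z_2|\le A\min(1.12N,\,1.27\rho)$.
* (b) $z_2^2\le0.47N^2$, $\ \Pi\le1.47N^2$, $\ \mathcal E\le3.94N^2$.
* (c) $-0.66N^2\le\sum z_nz_{n+1}\le1.19N^2$.
* (d) $\sum(n+1)|z_nz_{n+1}|\le1.6\Pi+1.5N^2$, and $\sum_n n|z_nz_{n+j}|\le2N^2$ for $j\ge2$.
* (e) $\big|\sum z_jz_kz_{j+k-1}\big|\le1.44N^3$, $\ |\langle z^3\rangle|\le6N^3$, $\ \langle z^4\rangle\le16N^4$.
* (f) $|T_n(z)|\le2\sqrt n\,\mathcal E^{3/2}$ and $\sum z_nT_n(z)\le2\mathcal E^2$.

*Proof.* Write $z=2\operatorname{Re}(\beta^2\psi)$ with $\psi=\sum z_n\beta^{n-2}$. Since $\langle z\rangle=0$, we have $\psi=\sum_{k\ge1}\psi_k\zeta^k$. Thus $\rho^2=\sum\psi_k^2$ and $[z]_1=q\psi_1$. Conformal invariance of the Dirichlet integral gives $N^2=\sum k\psi_k^2$. Evaluating $\psi$ at $\zeta=A$ and at $\zeta=0$ gives

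$$z_2=\sum\psi_kA^k=Az_3-A^2z_4+A^3z_5-\cdots.\tag{4}$$

Now (a) and (b) follow from Cauchy–Schwarz and $\sum q^k/k\le0.47$.

For (c), use $\sum_{n\ge3}|z_nz_{n+1}|\le N^2/2$, together with $z_2z_3\ge-0.16N^2$, which follows from (4).

For the first part of (d), use $4|z_3z_4|\le1.6z_3^2+2.5z_4^2$ and $5|z_4z_5|\le2.1z_4^2+3z_5^2$, and split the other products evenly. The second sum is at most $\sqrt{\mathcal E}\,N$.

Since $\sum_{0<j<n}1/(j(n-j))\le1$, any sequence $(f_k)_{k\ge1}$ satisfies $\|f*f\|_{\ell^2}\le\sum kf_k^2$. Hence $\langle|\psi|^4\rangle\le N^4$, which gives the last two bounds in (e). The first sum in (e) is at most

$$z_2^2|z_3|+|z_2|N^2+N^2\sqrt{(N^2-z_3^2)/3}\le1.44N^3.$$

Finally, (f) is Cauchy–Schwarz with the identity $\sum_{p+n=j+k}\min(j,k,p,n)=jk$. It is the energy inequality for the conformal flow on $\mathbb S^3$ [1], which has the same coefficients. ∎

## 4. Four identities

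The multiplier $|k|$ in the variable $x$ equals $P|D|$, where $|D|$ is the multiplier $|n|$ in the variable $\varphi$. So (2) becomes

$$PW+\Theta+\mathcal R=0.\tag{5}$$

The three terms are as follows. First, the coefficient of $e^{in\varphi}$ in $W$, for $n\ge0$, is

$$W_n=T_n(t)-2bnt_n+G\Big(2n\sum_{j+k=n}t_jt_k+4\sum_p(n+p)t_pt_{n+p}\Big),$$

where $t_1=d$ and $t_n=z_n$ for $n\ge2$. To see this, note that the cubic bracket has symbol

$$\tfrac13\big(|j+k+l|+|j|+|k|+|l|-|j+k|-|j+l|-|k+l|\big).$$

For $n=j+k+l\ge0$ this vanishes unless exactly one frequency is negative, say $l=-p$. In that case it equals $\frac23\min(j,k,p,n)$.

Second, with $\kappa=2\lambda C-\alpha-G$ and $e_0=(\kappa+G)^2-4G\lambda C-b+\sigma$,

$$\Theta=y^2+2Gt-b+\sigma=4\lambda^2P^2-4\lambda\kappa P+e_0+(4\lambda P-2\kappa)z+z^2 .$$

Third, the finite-depth part is $\mathcal R=2\sum r_kH_k\cos kx$, where

$$H_k(x)=\frac1{2\pi}\int_{-\pi}^{\pi}\Big(\tfrac13(\tilde t-t)^3+G(t+\tilde t)^2-2b\tilde t\Big)\cos k\tilde x\,d\tilde x .$$

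A tilde denotes evaluation at $\tilde x$.

**Testing against $1,\cos\varphi,\cos2\varphi$** in $L^2(dx)$ gives

$$4Gd^2+4\lambda^2C-4\lambda\kappa+e_0+4\lambda w=0,$$
$$2d(\lambda-\omega)-Ae_0+2dv=0,\qquad 4Gd^2+qe_0+4\lambda qu=0,$$

where $u,v,w$ are defined by

$$\begin{aligned}4\lambda w&=4G\mathcal E+2\rho^2+4G\sum r_k[t]_k^2,\\
2dv&=8Gdz_2+4d\Pi+T_1(z)+4G\sum(n+1)z_nz_{n+1}+\langle(z^2+\mathcal R)\cos\varphi\rangle,\\
4\lambda qu&=12Gdz_3-4(\omega-\lambda)z_2+4d\sum z_nz_{n+1}+T_2(z)\\&\qquad+4G\sum(n+2)z_nz_{n+2}+\langle(z^2+\mathcal R)\cos2\varphi\rangle .\end{aligned}$$

Put $\kappa_0=\lambda(C-2GE)$. Solving the three equations gives

$$e_0=-4G\lambda^2E^2-4\lambda u,\qquad \nu=\frac{2u}E+v,\qquad\kappa=\kappa_0-u+w.\tag{6}$$

Substituting (6) into the definition of $e_0$, we get

$$0=F:=\lambda^2-\lambda+2G\lambda(2\lambda E-E-C)+4G^2\lambda E(\lambda E-1)+\sigma-v+2\kappa_0w+\vartheta(u),\tag{7}$$

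where $\vartheta(u)=-\chi u+(G+w-u)^2$ and $\chi=2\kappa_0+2/E-4\lambda$.

**Testing against $z/2$** gives

$$\begin{aligned}2bN^2+4(\omega-\lambda)\Pi+2\kappa\rho^2={}&4Gd^2z_2+8Gd\sum(n+1)z_nz_{n+1}+\tfrac12\langle z\mathcal R\rangle\\&+6d\sum z_jz_kz_{j+k-1}+\sum z_nT_n(z)\\&+6G\sum(j+k)z_jz_kz_{j+k}+\tfrac12\langle z^3\rangle .\end{aligned}\tag{8}$$

## 5. Remainder estimates

**Lemma 5.** *Let*

$$u_0=\frac{4r}E\big(\omega+G\lambda(3C-2)\big),\qquad v_0=\frac{4r}{E^2}\big(d^2-\omega-3G\lambda(C-1)\big),$$

*and put $\varepsilon_u=r(0.26+1.7a)+0.131|\nu|$ and $\varepsilon_v=r(0.11+0.66a)$. Then*

$$-\varepsilon_u-(0.014+0.29G)d\le u-u_0\le\varepsilon_u+0.03d,\tag{9}$$
$$-\varepsilon_v-0.009\le v-v_0\le\varepsilon_v+0.017,\tag{10}$$
$$\tfrac12\langle z\mathcal R\rangle\le r\lambda q\big(4d(\lambda-0.28)+0.77\big)\rho+0.49d\rho^2+(1.24d+0.02)N^3,\tag{11}$$
$$\big|X_1-4a^2(\lambda+4G\lambda C+\nu)\big|\le0.41a^2,\qquad0\le w\le0.0155\lambda q.\tag{12}$$

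*Proof.* Split $H_k=H_k^0+L_k+M_k$ into its parts of order $0$, order $1$ and order at least $2$ in $z$. Put $\Delta=\tilde t^0-t^0$ and $\delta=\tilde z-z$. Then $|\Delta|\le4d$ and $|\delta|\le2d/3$. The means over $(x,\tilde x)$ of $\Delta^2$, $\delta^2$ and $(z+\tilde z)^2$ are $8ad$, $4\rho^2$ and $4\rho^2$.

*Order zero.* By (3),

$$H_k^0=4\lambda A^k\Big\{\tfrac12(t^0)^2-\lambda(k-C)t^0+\lambda^2\Big(\frac{k^2+2}3-kC\Big)-\omega+G\big(t^0+\lambda(k-C)\big)\Big\}.$$

The brace has modulus at most $5$ for $k=2$, because $S|2-C|\le0.6$. For $k\ge3$ its modulus is at most $2k^2$. Hence

$$\sum_{k\ge2}r_k\sup|H_k^0|\le0.77\,r\lambda q.\tag{13}$$

For $k=1$ the formula reads

$$H_1^0=4a\{\lambda^2(E-2EP+2P^2)-\omega+G\lambda(2P+1-3C)\}.$$

Its constant term in $P$ is $H_*=4a(\lambda^2E-\omega-G\lambda(3C-1))$. Since $0.28d\le A(\omega+G\lambda(3C-1))\le0.88d$, we get

$$|H_*[z]_1|\le4\lambda q\,d(\lambda-0.28)\rho.\tag{14}$$

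We also have the explicit means

$$\begin{aligned}\langle(1,P,P^2)\cos x\cos\varphi\rangle&=(1/E,\ 1/E,\ C/2),\\ \langle(1,P,P^2)\cos x\cos2\varphi\rangle&=(-2A/E,\ -A/E,\ 0).\end{aligned}\tag{15}$$

They show that $2rH_1^0\cos x$ contributes exactly $u_0$ to $u$ and $v_0$ to $v$.

*Higher orders.* The integrands of $L_k$ and $M_k$ are $\cos k\tilde x$ times

$$\Delta^2\delta+2G(t^0+\tilde t^0)(z+\tilde z)-2b\tilde z\qquad\text{and}\qquad\Delta\delta^2+\tfrac13\delta^3+G(z+\tilde z)^2 .$$

Cauchy–Schwarz gives $\langle|L_k|\rangle\le(3.2+23.1d)N$ and $\langle|M_k|\rangle\le0.88dN$.

We treat $L_1$ exactly. Both $P\cos x$ and $P^2\cos x$ are orthogonal to $z$, so

$$L_1=4a\big(\lambda(2P-E)+G\big)z+[z]_1\big(4\lambda^2P^2+4G\lambda P-2B\big).$$

By (3), $\lambda^2\langle(2P-E)^2\cos^2x\rangle=d^2/2+ad+2a^2\le1.518^2$. With (15), this gives

$$|\langle L_1\cos x\cos n\varphi\rangle|\le(8.75a+d)N\qquad(n=1,2).$$

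So for $n=1,2$,

$$\begin{aligned}\big|\langle(\mathcal R-2rH_1^0\cos x)\cos n\varphi\rangle\big|&\le\tfrac4\pi(0.77)r\lambda q+r(0.24+17.5a+5.54d)N\\&\le r\lambda q(1.04+6.8a).\end{aligned}$$

*Proof of (9) and (10).* We have $\omega-\lambda=2Gd/A+\nu$, so (4) gives

$$12Gdz_3-4(\omega-\lambda)z_2=4Gd(z_3+2Az_4-2A^2z_5+\cdots)-4\nu z_2 .$$

The modulus of this is at most $(6Gd+2.75|\nu|)N$. By Lemma 4, the other terms of $4\lambda qu$ not involving $\mathcal R$ have sum in $[-0.28dN,\,0.39dN]$. The terms of $2dv$ not involving $\mathcal R$ have sum in $[-0.35dN,\,0.65dN]$. Dividing by $4\lambda q$ and by $2d$ gives (9) and (10).

*Proof of (11).* The order-zero part is bounded by (13) and (14).

The $[z]_1$ term of $L_1$ contributes $-2rB[z]_1^2\le0$. Since $\lambda|2P-E|\le(2+A)d$, the other term of $L_1$ contributes at most $0.425d\rho^2$.

For the remaining terms, symmetrize in $x$ and $\tilde x$. The $L_k$ with $k\ge2$ contribute at most

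$$0.037r(8d^2+4Gd)\cdot4\rho^2\le0.063d\rho^2.$$

By Lemma 4(e), the means of $(z\pm\tilde z)^4$ are at most $56N^4$. The means of $|z\pm\tilde z|^3$ are therefore at most $15N^3$. So the $M_k$ contribute at most $1.037r(2.12d+0.02)\cdot15N^3$.

*Proof of (12).* With $Y=2\lambda P+z$ we have $X_1=\frac14[Y^2]_1^2+[Y]_1[BY-GY^2-\frac13Y^3]_1$. Orthogonality gives

$$[Y]_1=2a+[z]_1,\qquad[Y^2]_1=4\lambda d+\epsilon_2,\qquad\tfrac13[Y^3]_1=4\lambda^2Cd+\epsilon_3,$$

with $|\epsilon_2|\le2N^2$ and $|\epsilon_3|\le6.8N^2$.

In the expansion of $X_1$, the term of order zero is $4a^2(\lambda+4G\lambda C+\nu)$. The linear term is $-H_*[z]_1$, of modulus at most $0.215a^2$. The rest has modulus at most $14.3N^2\le0.195a^2$.

The bound on $w$ follows from $N^2\le0.0136a^2$ and

$$1.95a\le[t]_1\le2.05a,\qquad|[t]_k|\le2.19\lambda q\quad(k\ge2).\tag{16}$$

This proves the lemma. ∎

## 6. Proof of Proposition 3

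### Step 1: the bounds on $\nu$

By (6), the main part of $\nu$ is

$$2u_0/E+v_0=r\big(4a^2+(1-q)^2(\omega+G\lambda(3C-1))\big).$$

The second summand in the bracket lies between $0.65(1-q)^2$ and $1.62$. So (9) and (10) give

$$\nu\le r(4a^2+2.36a+1.99)+0.06a+0.05<0.25 .$$

If $\nu<0$, they give

$$\nu\ge r(4a^2-2.36a-0.02)-0.052a-0.0182>-0.06 .$$

Also, (10) gives $-0.072\le v\le0.07$. Since $u=\frac E2(\nu-v)$, we obtain

$$-0.21\le u\le1.6\nu+0.116,\qquad\text{and}\qquad u<0\ \Rightarrow\ |\nu|\le0.07.\tag{17}$$

### Step 2: the bounds on $\lambda$

We show that (7) fails at both endpoints. Let $f=bt-Gt^2-t^3/3$. From $|t|\le7d/3$ and $d^2+0.65\le b\le3.55$ we get $|f|\le4.9$. Also $|[f]_k|\le\frac2\pi\sup|f|$.

**Suppose $\lambda=1.1$.** Then $C\le1.62$ and $-1.56\le\chi<0$.

By (16), $X_k\ge-6.9\lambda q$ for $k\ge2$. With (12), this gives $\sigma\ge12ra^2$. By (10), $v\le4ra^2+0.017$. By (9) and (17), $u\ge-0.046$. The remaining terms of $F$ are nonnegative, so

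$$F\ge0.11-0.017-1.56\cdot0.046>0 .$$

**Suppose $\lambda=0.72$.** Then $a\le0.44$, $b\le3.12$ and $|f|\le4.13$. For $k\ge2$,

$$|[t^2]_k|\le4\lambda^2A^k(k-1)+4\sqrt2\,dN+2N^2\le3.65q,$$

so $X_k\le5.4q$. With (12), this gives

$$\sigma+2\kappa_0w\le0.36q+0.913GqC+0.317q\nu .$$

The sum of $0.913GqC$ and the two explicit $G$-terms in (7) is at most

$$G\big(0.6336-0.8064C+0.913qC+0.1152E(0.72E-1)\big).$$

The bracket is convex in $C$ and is less than $0.1$ at $C=1$ and at $C=2.2$. Therefore

$$F\le-0.197+0.36q+0.317q\nu-v+\vartheta(u).\tag{18}$$

Repeating Step 1 with $\lambda=0.72$ gives $\nu\le0.147+0.17|\nu|$, so $\nu\le0.18$. Then (9) and (10) give

$$u\le0.112+0.115A-0.056A^2<0.165,$$
$$-v\le r(1.426-3.54q)+0.009\le0.063-0.132q .$$

*Case $u\ge0$.* Here (18) gives $F\le-0.134+0.286q+\vartheta(u)$. The function $\vartheta$ is convex, so it suffices to check $u=0$ and $u=0.165$. We have $\vartheta(0)\le0.002$. The value $\vartheta(0.165)$ is largest when $G=0.04$ and $w=0$. Using $C\ge1+2q$, it is at most $0.127-0.27q$. Both bounds give $F<0$.

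*Case $u<0$.* Here $\nu<v$, so (18) gives $F\le-0.134+0.228q+\vartheta(u)$. By (9) and (17), $|u|\le0.036+0.41G$. Also $\chi\le0.913-9.2G$. Hence $\vartheta(u)\le0.033+0.01$, and again $F<0$.

### Step 3: the bound on $N$

Suppose $N=0.19\lambda q$, and put $\theta=\rho/N\in[0,1]$. In (8), substitute $b=d^2+\lambda+2Gd/A+\nu$ and $\kappa\ge\kappa_0-u$. We estimate the terms in five groups.

* By Lemma 4(d) and $1/A\ge1.6$,
$$\frac{4Gd}A(N^2+2\Pi)-8Gd\sum(n+1)z_nz_{n+1}\ge-0.224dN^2 .$$
* By Step 1 and (17), $\ 2\nu N^2+4\nu\Pi-2u\rho^2\ge-0.54N^2$.
* Since $\lambda C\ge0.47\lambda+0.88d$, we have $2\kappa_0\ge0.5+1.61d$.
* By Lemma 4(a), $\ 4Gd^2|z_2|\le0.843\,dE\min(1.12,\,1.27\theta)N^2$. By convexity, $E\le2+0.86d$.
* The last four terms of (8), together with the last term of (11), are at most
$$(9.88d+4.62)N^3+0.16dN^2\le(0.37d^2+0.33d)N^2 .$$

Now use (11) and divide by $N^2$. The remaining explicit dependence on $\lambda$ is $2\lambda-0.79d(\lambda-0.28)\theta$. This increases with $\lambda$, so we may replace $\lambda$ by $0.72$. We obtain

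$$\begin{aligned}0\ge{}&0.9-0.56d+1.63d^2+(0.5+1.12d)\theta^2-(0.35d+0.16)\theta\\&-0.843(2d+0.86d^2)\min(1.12,\,1.27\theta).\end{aligned}$$

The right side increases for $\theta\ge0.882$. For $\theta\le0.882$ it is at least

$$(0.61+0.6\theta)-1.9d+(1.63-0.93\theta)d^2 .$$

The product of the two brackets is concave in $\theta$. At $\theta=0$ and at $\theta=0.882$ it exceeds $0.92$, which is larger than $1.9^2/4$. So this quadratic in $d$ is positive, a contradiction.

### Step 4: summability and compactness

Crude bounds suffice here. Let $\|\cdot\|$ be the sum of the moduli of the Fourier coefficients in $\varphi$, and let $N_1=\sum n|z_n|$. We have

$$\|1/P\|\le4.2,\qquad\|\cos kx\|\le(1+2A)^k,\qquad\|t\|\le7d/3,\qquad\|H_k\|\le87d.$$

Thus $\|\mathcal R/P\|\le70d$. By (6) and (17), $|e_0|\le3.7$ and $|\kappa|\le2.4$. Dividing (5) by $P$ now gives $\sum_{n\ge2}|W_n|\le50d$.

In $\sum_n|T_n(t)|$, the terms with a factor $t_1$ contribute at most $17d$. In the other terms, take $k\le j$ by symmetry, and use $p<2j$ and $\min(j,k,p,n)\le\sqrt{kp}$. They contribute at most $4\sqrt2\,\mathcal EN_1\le0.06N_1$. The $G$-terms of $W_n$ contribute at most $0.53(d+N_1)$.

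Since $2b\ge1.3$, we conclude that $N_1\le100d$. Splitting the sum at $n=10^5$ gives

$$\sum|z_n|\le(0.69+\sqrt{12.1})N+10^{-5}N_1<d/6 .$$

Next, $b-2Gt\ge0.65+d^2-0.19d>0.6$. Rewrite (5) as

$$2(b-2Gt)|D|t=2\sum T_n(t)\cos n\varphi+G\big(|D|(t^2)-2t|D|t\big)+(\Theta+\mathcal R)/P .$$

The symbols of the first two terms on the right are bounded by twice the smallest of the input frequencies in modulus.

Suppose $t$ is bounded in the norm $\sum(1+|n|)^j|t_n|$ for some $j\ge1$. Then the right side is bounded in that norm. So is $(b-2Gt)^{-1}$, by a Neumann series, since $2G\|t\|<b/2$. Hence $t$ is bounded in the norm of order $j+1$.

By induction, every $C^j$ norm of $\eta$ is bounded. Since $\alpha$ and $b$ are bounded, so are $m$ and $Q$.

### Step 5: the bound on $d$

This is the only step that uses the inequality $\xi<\pi$ directly. We have

$$\xi=x+2d\sin\varphi+2\sum z_n\sin n\varphi+2\sum\frac{r_k}k[t]_k\sin kx .$$

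The last sum is nonnegative on $(0,\pi)$, by (16) and $|\sin kx|\le k\sin x$.

Suppose $d=1.4$, and average over $\pi/2\le\varphi\le2\pi/3$. The function $x=2\arctan\big(\tan(\varphi/2)/(C+S)\big)$ is convex, and $C+S\le4.16$. So its average exceeds $0.607$.

The average of $\sin n\varphi$ is

$$g_n=\frac6{n\pi}\Big(\cos\frac{n\pi}2-\cos\frac{2n\pi}3\Big).$$

Summing the terms with $n\le12$ and using $|g_n|\le12/(n\pi)$ for the rest gives $\sum_{n\ge3}g_n^2/(n-2)\le0.87$. So the average of the $z$-term has modulus at most

$$2(0.478\cdot0.686+0.933)N<0.13.$$

The average of $\xi$ therefore exceeds $0.607+2.673-0.13>\pi$. This contradicts regularity and proves Proposition 3. ∎

## 7. Proof of Theorem 1

Let $I$ be the set of $s\in(0,s_*)$ for which $\eta_s$ has a frame satisfying (T). We show that $I=(0,s_*)$.

**Frames.** Put $U(\zeta)=\sum_{k\ge1}[\eta]_k\zeta^k$. By (3), $(A,\lambda)$ is a frame exactly when

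$$U(A)=\frac{2\lambda q}{1-q},\qquad AU'(A)=\frac{2\lambda q}{(1-q)^2}.$$

The first equation defines $\lambda$. The second then says that $A$ is a critical point of $V(\zeta)=U(\zeta)\sqrt{1-\zeta^2}/\zeta$.

**$I$ is open.** In a frame, $U=2\lambda A\zeta/(1-A\zeta)+\beta^2\psi$. Hence

$$\frac{V''(A)}{V(A)}=-\frac{1-2z_2/(dA)}{(1-q)^2}.$$

This is nonzero under (T), by Lemma 4(a). So the frame continues to nearby values of $s$. By Proposition 3 the inequalities (T) are strict, so they persist.

**$I$ is closed in $(0,s_*)$.** Along a convergent sequence in $I$, pass to a subsequence on which the frames converge. The limit of $A$ is positive, since otherwise $d\to0$ and the limiting profile would be flat. The conditions (T) pass to the limit.

**$I$ is nonempty.** Put $\varepsilon=[\eta_s]_1\sim s/2$. At the flat state, the linearization of (2) multiplies mode $k$ by $2c^2(K_1-K_k)$, which is nonzero for $k\ge2$. Solving for these modes gives, in $C^2$,

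$$\eta_s=h+2\varepsilon\cos x+\frac{\varepsilon^2}{\lambda_0}\cos2x+o(\varepsilon^2),\qquad\lambda_0=\frac{c^2\tanh h}{1+2GK_1+GK_2}.$$

So $V$ has a critical point $A=\varepsilon/(2\lambda_0)+o(\varepsilon)$. In this frame $z=o(\varepsilon^2)$, $\lambda\to\lambda_0$ and $\nu\to c^2-\lambda_0(1+4G)$.

Since $0.964\le c\le1.039$, these two limits lie in $[0.76,1.08]$ and $[0,0.05]$. Thus (T) holds for small $s$.

**The curve ends by touching.** We now have $I=(0,s_*)$. By Proposition 3, the curve is bounded in every $C^j$ and satisfies $Q-2g\eta\ge0.6\gamma^2$. This excludes (A1), so (A2) holds. The bounds extend to $s_*$ by continuity. This proves parts 1 and 2.

**The touching wave overhangs.** At $s_*$ we have $\xi(x_0)=\xi(\pi)=\pi$. Suppose that $\xi'\ge0$ everywhere. Then $\xi=\pi$ on $[x_0,2\pi-x_0]$. By reflection, $\xi+i\eta$ extends analytically across $x=\pi$, and $Z(\pi)=0$.

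The harmonic extension of $\pi-\xi$ is nonnegative in the half-period rectangle, as it is for $s<s_*$. So it vanishes to order at most two at the corner, and the zero of $Z$ is simple. Then $|J|=(b-2Gt)^{1/2}|Z|$ is comparable to $|x-\pi|$. This is impossible, because $J$ is smooth and even about $\pi$.

Hence $\min\xi'<0$ at $s_*$. At $s=0$ we have $\xi'\equiv1$, and $\min\xi'$ is continuous in $s$. Take $s_1$ to be its last zero in $(0,s_*)$. This proves part 3. ∎
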